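\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Vol}{Vol}

\newtheorem{theorem}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}
\title{Moment measures and complete toric\\ shrinking K\"ahler--Ricci solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every smooth non-compact toric Fano fibration carries a complete shrinking gradient K\"ahler--Ricci soliton. This is the non-compact counterpart of the theorem of Wang and Zhu. The soliton comes from the Hessian metric that the moment-measure construction attaches to an exponential measure on the anticanonical polyhedron.

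We then show that all of these solitons have bounded curvature, and that the curvature decays quadratically when the manifold resolves an isolated cone singularity.
\end{abstract}

\section{Introduction and main results}

A \emph{shrinking gradient K\"ahler--Ricci soliton}, or \emph{shrinker}, is a K\"ahler manifold $(M,\omega)$ with a function $f$ such that $\nabla f$ is real holomorphic and
\begin{equation}\label{eq:soliton}
\Ric(\omega)+\ddb f=\omega .
\end{equation}
Complete shrinkers are the models for finite-time singularities of the K\"ahler--Ricci flow. A compact shrinker is a Fano manifold, and Wang and Zhu \cite{WZ} proved that every toric Fano manifold carries one.

A singularity that forms along a proper subvariety calls for a non-compact model, and these are harder to find. Most known examples come from a reduction to ordinary differential equations \cite{FIK,DW,Fut}. A notable exception is the shrinker on the blow-up of $\PP^1\times\CC$ at a point, obtained in \cite{BCCD} as a limit of a flow. Sun and Zhang \cite{SZ} showed that a complete shrinker is always a Fano fibration over an affine cone, and conjectured a stability criterion for existence. On toric manifolds, Cifarelli \cite{Cif} proved uniqueness, and continuity paths aimed at existence were set up in \cite{CCD,BCD}. This leaves the following problem:
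\begin{center}
\emph{Does every smooth toric Fano fibration carry a complete shrinker?}
\end{center}

To describe these manifolds, let $\nu_1,\dots,\nu_N\in\ZZ^n$ and let
$$
P=\{y\in\RR^n:\ \ell_i(y):=1+\ip{\nu_i}{y}\geq0,\ i=1,\dots,N\}
$$
be an unbounded polyhedron that contains no line and has $N$ facets. We assume that $P$ is \emph{Delzant}: exactly $n$ facets meet at each vertex, and their normals form a basis of $\ZZ^n$. We identify a vertex with the set $I\subset\{1,\dots,N\}$ of facets through it. Let $M$ be the toric manifold of the normal fan of $P$, and let $\cC=\{y:\ip{\nu_i}{y}\ge0\text{ for all }i\}$ be the recession cone. There is a projective morphism
$$
\pi:M\to Y=\operatorname{Spec}\CC[\cC\cap\ZZ^n]
$$
for which $-K_M$ is relatively ample, and this is what we mean by a smooth toric Fano fibration. For example, the normals $e_1,e_2,-e_1-e_2,e_3,e_1+e_3$ give the blow-up of $\PP^2\times\CC$ along a line in the central fiber. We assume $N>n$, since $N=n$ gives flat $\CC^n$.

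The function $\xi\mapsto\int_Pe^{-\ip{\xi}{y}}dy$ is finite exactly when $\xi$ is positive on $\cC\setminus\{0\}$. On this open cone it is strictly convex and proper. Its minimizer $b$ is the only vector for which
\begin{equation}\label{eq:measure}
\mu_P=e^{-\ip{b}{y}}\mathbf 1_P(y)\,dy
\end{equation}
is a finite centered measure. Our first result answers the question above.

\begin{theorem}\label{thm:exist}
The manifold $M$ carries a complete shrinker that is invariant under the compact torus $T^n$. Its moment map $y:M\to P$ is proper and onto, and $f=\ip{b}{y}$. On the open orbit, $\omega=\ddb\vphi$ for a smooth convex function $\vphi:\RR^n\to\RR$ whose moment measure is $\mu_P$.
\end{theorem}

No assumption is made on the behavior of $M$ at infinity. The cone $Y$ may have any dimension, its singularities need not be isolated, and $\pi$ may have singular fibers away from the apex.

A second well-known problem asks whether complete shrinkers have bounded curvature. This holds for K\"ahler surfaces, by Li and Wang \cite{LW}. We prove it for the solitons of Theorem \ref{thm:exist} in every dimension, with a bound that can be read off from $P$. For $y\in P$ set
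$$
\rho(y)=\max_{I\text{ a vertex}}\ \min_{i\notin I}\ \ell_i(y).
$$

\begin{theorem}\label{thm:curv}
Let $\omega$ be as in Theorem \ref{thm:exist}. There is a constant $C$ such that
$$
|\Rm|\leq \frac{C}{\rho(y)}\qquad\text{on }M.
$$
Consequently, $\omega$ has bounded curvature. If $\pi$ is an isomorphism over the complement of the apex of $Y$, then $|\Rm|\le C(1+d)^{-2}$, where $d$ is the distance to a fixed point.
\end{theorem}

By \cite{Cif}, $M$ has at most one complete $T^n$-invariant shrinker up to biholomorphism. So it has exactly one, and every such shrinker has bounded curvature. Quadratic curvature decay makes a shrinker asymptotically conical \cite{CDS}, so the last assertion of Theorem \ref{thm:curv} provides the asymptotically conical toric shrinkers sought in \cite{BCD}.

\subsection{Ideas of the proof}

We start from a construction of Dudarov and Mikulincer \cite{DM}. To obstruct Lipschitz transport, they take a radial log-concave measure on $\RR^2$ with exponential tails and solve the moment-measure problem for it. They show that the potential is finite everywhere, that its radial second derivative grows like its first derivative, and that its Hessian metric is complete and has bounded curvature. By a theorem of Kolesnikov \cite{Kol}, the resulting weighted manifold satisfies $\mathrm{CD}(\frac12,\infty)$.

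We follow the same plan for the exponential measure \eqref{eq:measure}. Its moment-measure equation is
\begin{equation}\label{eq:MA}
\det D^2\vphi=e^{\ip{b}{\nabla\vphi}-\vphi},
\end{equation}
which is also the soliton equation on the open orbit. A weak solution exists by \cite{CK}. What is missing is finiteness, smoothness across the toric divisors, completeness, and control of the curvature.

In \cite{DM} the growth of the potential comes from a radial differential equation, which we do not have. It is replaced by the inequality
\begin{equation}\label{eq:key}
D^2\vphi(\nu_i,\nu_i)\le \ell_i(\nabla\vphi).
\end{equation}
We prove \eqref{eq:key} for bounded truncations of $P$, where smooth solutions are known to exist. It does not depend on the truncation, and it keeps the potentials finite in the limit. It also shows that functions of the moment map make good cut-off functions, so that the usual second-order estimates can be localized. This gives Theorem \ref{thm:exist}.

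For Theorem \ref{thm:curv} we need a reverse inequality, and in view of \eqref{eq:key} it is enough to bound the Jacobian $\det D^2\vphi$ from below. There are two hurdles.
\begin{enumerate}
\item The distances from a point to the different facets can have very different sizes, so $D^2\vphi$ has eigenvalues on many scales.
\item Ruling out collapsed torus orbits, by means of the logarithmic Sobolev inequality that comes with $\mathrm{CD}(\frac12,\infty)$, controls only the smallest of these scales.
\end{enumerate}
We therefore run the self-similar K\"ahler--Ricci flow, along which the polyhedron shrinks. Each scale is the smallest one at some time. We estimate it at that time, and a barrier argument and a Schwarz lemma preserve the estimate afterwards. There are at most $N$ scales, so the constants stay bounded.

\subsection{Related work}

The compact theory that we use goes back to \cite{WZ}. It was extended to general simple polytopes by Donaldson \cite{Don} and Legendre \cite{Leg}, and to convex bodies by Berman and Berndtsson \cite{BB}. Cordero-Erausquin and Klartag \cite{CK} removed the boundedness of the support, at the price of a potential that may be non-smooth and infinite somewhere.

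The closest works on the non-compact problem are \cite{Cif,CCD,BCD}. The real Monge--Amp\`ere formulation on an unbounded polyhedron is developed in \cite{Cif}. The papers \cite{CCD,BCD} treat cylindrical and conical ends, respectively. They prescribe the asymptotics of the metric and solve the equation at the start of a continuity path. We prescribe only the polyhedron, and recover the curvature decay afterwards. We are not aware of an earlier existence theorem or curvature bound covering all toric Fano fibrations.

Several of our local tools are classical. The proof of \eqref{eq:key} is a Pogorelov-type computation, close to the one in Klartag's Hessian bound for compactly supported moment measures \cite{Kla}. We also use Calabi's third-order estimate \cite{Cal} in the form given in \cite{PSS}, Perelman's non-collapsing argument \cite{Per} in the form available on shrinkers \cite{CN}, and the local curvature estimates of Sherman and Weinkove \cite{ShW}, which we repeat with different cut-off functions.

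\section{Preliminaries}

Throughout, $c$ and $C$ are positive constants that may change from line to line. They depend only on $P$ and on the parameters in the statement being proved.

\paragraph{Moment measures:}
The moment measure of a convex function $\vphi$ is $(\nabla\vphi)_\#(e^{-\vphi}dx)$. Let $\bar\mu$ be its normalization to a probability measure, and let $u=\vphi^*$ be the Legendre transform. If $\vphi$ is finite and $e^{-\vphi}$ is integrable, then \cite[Theorem 8]{CK}, applied to $\vphi$ and $|x|^2/2$, gives
\begin{equation}\label{eq:prekopa}
\int u\,d\bar\mu\le\log\int e^{-\vphi}dx+\frac12\int|y|^2d\bar\mu .
\end{equation}

\paragraph{Toric K\"ahler metrics:}
On the open orbit $(\CC^*)^n$ we use the logarithms $x\in\RR^n$ of the squared moduli and the arguments $\theta\in T^n$. For a vertex $I$, write $x=\sum_{k\in I}x^k\nu_k$. The vertex defines a chart $\CC^n_I$ with coordinates $z_k$ such that $x^k=\log|z_k|^2$, and these charts cover $M$. A smooth convex function $\vphi$ on $\RR^n$ is \emph{regular at $I$} if
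$$
\psi^I=\vphi+\sum_{k\in I}x^k
$$
extends to a smooth strictly plurisubharmonic function on $\CC^n_I$. In that case $y=\nabla\vphi$ extends smoothly, because $\partial\psi^I/\partial x^k=\ell_k(y)$. For $\xi\in\RR^n$, the derivative $\partial_\xi$ in the $x$ variable extends to a real holomorphic vector field.

If $\vphi$ is regular at all vertices of $P$, then $\omega=\ddb\psi^I$ is a K\"ahler form on $M$, and the difference of two such potentials is a smooth function on $M$. Write $\tau=D^2\vphi=(D^2u)^{-1}$. We normalize the Riemannian metric as
$$
g=\tau(dx,dx)+4\tau(d\theta,d\theta)=\tau^{-1}(dy,dy)+4\tau(d\theta,d\theta),\qquad d\Vol=2^n\,dy\,d\theta.
$$
Then $\Delta h=\tr_\omega\ddb h$. For invariant functions, $\Delta h=\tr(\tau^{-1}D^2h)$ and $|\nabla h|^2=\tau^{-1}(Dh,Dh)$, with derivatives taken in $x$. Also $\Ric(\omega)=-\ddb\log\det\tau$ and $\Scal=-\Delta\log\det\tau$. Thus \eqref{eq:MA} implies \eqref{eq:soliton} with $f=\ip by$ and $\nabla f=\partial_b$. In Riemannian terms this reads $\Ric_g+\nabla^2f=g/2$. In a chart, \eqref{eq:MA} becomes
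\begin{equation}\label{eq:chartMA}
\det(\psi^I_{k\bar l})=e^{f-\psi^I}.
\end{equation}

Regularity at a vertex makes sense for any simple polytope with real normals, and for compact polytopes it is the usual reformulation of Guillemin's boundary conditions. We will use the following form of the Wang--Zhu theorem.

\begin{theorem}[\cite{Leg}, extending \cite{WZ,Don}]\label{thm:compact}
Let $Q$ be a compact simple polytope with facet inequalities $1+\ip{\nu_i}{y}\ge0$, where $\nu_i\in\RR^n$. Let $\xi$ satisfy $\int_Qye^{-\ip\xi y}dy=0$. Then there is a smooth convex solution of $\det D^2\vphi=e^{\ip{\xi}{\nabla\vphi}-\vphi}$ that is regular at every vertex of $Q$ and whose gradient is a diffeomorphism from $\RR^n$ onto the interior of $Q$. The images of the charts under the extended map $y$ cover $Q$.
\end{theorem}

\paragraph{The K\"ahler--Ricci flow:}
Let $\partial_t\omega=-\Ric(\omega)$ and $\Box=\partial_t-\Delta$. Let $H$ be a local holomorphic function. Let $\Gamma$ be the difference between the Levi-Civita connections of $\omega$ and of a flat K\"ahler metric. Neither $H$ nor the flat metric depends on time. The following formulas are standard \cite{PSS,SoW}:
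\begin{gather}
\Box|H|^2=-|\partial H|^2,\qquad \Box|\partial H|^2=-|\nabla\partial H|^2,\qquad\Box\log|\partial H|^2\le0,\label{eq:schwarz}\\
\Box|\Gamma|^2=-|\nabla\Gamma|^2-|\bar\nabla\Gamma|^2,\qquad\bar\nabla\Gamma=-\Rm,\qquad \Box|\Rm|^2\le-c|\nabla\Rm|^2+C|\Rm|^3.\label{eq:PSS}
\end{gather}

\begin{lem}\label{lem:cutoff}
Let $\chi\ge0$ be smooth on a compact region of space-time and vanish on its parabolic boundary. Assume $\chi+|\nabla\chi|+|\Box\chi|\le C$, and let $F,F_0,F_1,F_2\ge0$.
\begin{enumerate}
\item If $\Box F\le-cF^2+C$, then $\chi^2F\le C'$.
\item If $F_0\le C$ and
$$
\Box F_0\le-c(F_1+|\nabla F_0|^2),\qquad \Box F_1\le-F_2+CF_1^{3/2},\qquad|\nabla F_1|^2\le CF_1F_2,
$$
then $\chi^2F_1\le C'$.
\end{enumerate}
Here $C'$ depends only on $c$ and $C$.
\end{lem}
\begin{proof}
At a positive maximum of $\chi^2F$ we have $\nabla F/F=-2\nabla\chi/\chi$, so
$$
0\le\Box\log(\chi^2F)\le-cF+\frac CF+\frac{C''}{\chi^2}.
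$$
This proves the first claim. For the second, put $F=(K+F_0)F_1$. Then
$$
\Box F\le-cF_1^2-cF_1|\nabla F_0|^2-KF_2+C(K+C)F_1^{3/2}+2|\nabla F_0|\sqrt{CF_1F_2}.
$$
When $K\ge C/c$, the second and third terms absorb the last one, and the first claim applies to $F$.
\end{proof}

\section{Existence of the soliton}

\subsection{On the moment measure of a polytope}

We begin with two bounds that do not depend on the size of the polytope. The second one is the familiar non-negativity of scalar curvature on a shrinker.

\begin{lem}\label{lem:hessian}
In the setting of Theorem \ref{thm:compact}, for every facet normal $\nu_i$,
$$
\tau(\nu_i,\nu_i)\le1+\ip{\nu_i}{y},\qquad\text{and}\qquad\Scal=n+\ip\xi y-\tau(\xi,\xi)\ge0.
$$
\end{lem}
\begin{proof}
Let $L=\Delta-\partial_\xi$. For $\nu\in\RR^n$ put $w=\tau(\nu,\nu)$ and $W=\tr\big((\tau^{-1}\partial_\nu\tau)^2\big)$. Differentiating the equation once and twice in the direction $\nu$ gives
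\begin{equation}\label{eq:diff}
L\ip\nu y=-\ip\nu y,\qquad Lw=W-w.
\end{equation}
Since $Dw=(\partial_\nu\tau)\nu$, we have $|\nabla w|^2\le wW$, and therefore
\begin{equation}\label{eq:kato}
wLw\ge|\nabla w|^2-w^2.
\end{equation}
The function $w=\partial_\nu\ip\nu y$ is smooth in every chart, where $L$ is a smooth elliptic operator. So \eqref{eq:kato} holds throughout the charts, and $w$ is a continuous function on $Q$.

Take $\nu=(1-\eps)\nu_i$, so that $\ell=1+\ip\nu y$ is positive on $Q$. Note that $L\ell=1-\ell$ and $|\nabla\ell|^2=w$. Let $q>0$ be the maximum of $w/\ell$. Where it is attained, $w=q\ell$, $\nabla w=q\nabla\ell$ and $L(w-q\ell)\le0$. Hence
$$
0\ge w(Lw-qL\ell)\ge q^2w-w^2-qw(1-\ell)=w(q^2-q).
$$
Thus $q\le1$, and letting $\eps\to0$ proves the first bound.

Now take $\nu=\xi$ and $v=w-\ip\xi y$. The equation gives $\tr(\tau^{-1}\partial_\xi\tau)=v$. So $W\ge v^2/n$, and $Lv\ge v^2/n-v$ by \eqref{eq:diff}. The maximum principle gives $v\le n$. Finally, $\Scal=\Delta\vphi-\Delta\ip\xi y=n-v$.
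\end{proof}

\subsection{Understanding the growth of the potentials}

For large $j$, the set $P_j=P\cap\{\ip by\le j\}$ is a compact simple polytope that keeps all the vertices of $P$. Its new facet is given by $1-\ip by/j\ge0$. Let $b_j$ minimize $\int_{P_j}e^{-\ip\xi y}dy$, and let $Z_j$ be the minimum. These convex functions of $\xi$ converge uniformly near $b$, so $b_j\to b$ and $Z_j\to Z:=\mu_P(P)$.

Let $\vphi_j$ be given by Theorem \ref{thm:compact}, translated so that its minimum is at the origin, and let $u_j=\vphi_j^*$. Since $\vphi_j$ is regular at the vertices of $P$, it defines a smooth, incomplete shrinker $\omega_j$ on $M$. Its moment map is $y_j=\nabla\vphi_j$ and its soliton potential is $f_j=\ip{b_j}{y_j}$. Define
$$
B(y)=\sum_{i=1}^N\frac{\nu_i\otimes\nu_i}{\ell_i(y)}.
$$
Lemma \ref{lem:hessian} says that $\nu_i\otimes\nu_i/\ell_i\preceq D^2u_j$ for each $i$. Since the $\nu_i$ span $\RR^n$, it follows that
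\begin{equation}\label{eq:lower}
D^2u_j\succeq\frac1NB\succeq\frac{c}{1+|y|}\,\mathrm I_n.
\end{equation}

\begin{lem}\label{lem:growth}
For all large $j$ we have $u_j(y)\ge c|y|\log(1+|y|)-C$ on $P_j$. For each $\Lambda>0$, the functions $u_j$ with $j>\Lambda$ large are uniformly bounded in $C^{3/4}(P\cap\{\ip by\le\Lambda\})$.
\end{lem}
\begin{proof}
The function $u_j$ is minimal at the origin. Let $\bar\mu_j=Z_j^{-1}e^{-\ip{b_j}y}\mathbf 1_{P_j}dy$, and put
$$
a_j=u_j(0),\qquad A_j=\int(u_j-a_j)\,d\bar\mu_j\ge0.
$$
Since $\int e^{-\vphi_j}=Z_j$, inequality \eqref{eq:prekopa} gives $a_j+A_j\le C$.

The density of $\bar\mu_j$ is bounded below on a fixed ball around the origin. By convexity, $u_j-a_j\le CA_j$ on the ball of half the radius, and so $u_j-a_j\le1$ on a ball of radius $c/(1+A_j)$. Taking Legendre transforms,
$$
\vphi_j(x)\ge\frac{c|x|}{1+A_j}-a_j-1,\qquad\text{and hence}\qquad Z_j\le Ce^{a_j}(1+A_j)^n.
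$$
It follows that $A_j\le C+n\log(1+A_j)$. So $A_j$ and $|a_j|$ are bounded, and $\vphi_j\ge c|x|-C$.

The lower bound on $u_j$ now follows by integrating \eqref{eq:lower} along rays. For the H\"older bound, we change variables to get
$$
\int_{P_j}|\nabla u_j|^{4n}e^{-\ip{b_j}y}dy=\int_{\RR^n}|x|^{4n}e^{-\vphi_j}dx\le C,
$$
and apply Morrey's inequality.
\end{proof}

Let $K_T\subset M$ be the union over all vertices $I$ of the polydiscs $\{|z_k|^2\le e^T\}\subset\CC^n_I$. These compact sets exhaust $M$. The next lemma compares them with the sublevel sets of the moment maps.

\begin{lem}\label{lem:proper}
For each $T$, the functions $\psi^I_j$ and $y_j$ are bounded on the polydisc $\{|z_k|^2\le e^T\}$, uniformly in $j$. For each $\Lambda$ there is $T$ such that $\{\ip b{y_j}<\Lambda\}\subset K_T$ for all large $j$.
\end{lem}
\begin{proof}
By density we may work on the open orbit, where
$$
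\psi^I_j=\sup_{y\in P_j}\Big(\sum_{k\in I}x^k\ell_k(y)-u_j(y)\Big).
$$
Taking $y$ to be the vertex $I$ gives $\psi_j^I\ge-C$. The superlinear growth in Lemma \ref{lem:growth} gives $\psi^I_j\le C$ when all $x^k\le T+1$. By convexity, $\ell_k(y_j)=\partial\psi^I_j/\partial x^k$ is then bounded when all $x^k\le T$. This proves the first claim.

Suppose now that $y=y_j(x)$ satisfies $\ip by<\Lambda$. For a unit vector $m\in\cC$ and large $j$ we have $y+m\in P_j$, so
$$
\ip mx=\ip m{\nabla u_j(y)}\le u_j(y+m)-u_j(y)\le C.
$$
Since $b$ is positive on $\cC\setminus\{0\}$, the vector $x'=x-C'b$ is non-positive on $\cC$ for some fixed $C'$. The linear function $\ip{x'}\cdot$ then attains its maximum over $P$ at some vertex $I$. This means that $x'$ is a non-positive combination of the $\nu_k$ with $k\in I$. So the coordinates $x^k$ in that chart are bounded above.
\end{proof}

\subsection{Estimates across the toric divisors}

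Fix one of the metrics $\omega_j$ as a reference, and call it $\omega_0=\ddb\vphi_0$.

\begin{lem}\label{lem:C2}
For each $T$ we have $C^{-1}\omega_0\le\omega_j\le C\omega_0$ on $K_T$, for all large $j$.
\end{lem}
\begin{proof}
By Lemma \ref{lem:proper}, we can choose $\Lambda$ and $T'$ such that $\chi=\Lambda-\ip b{y_j}$ is at least $1$ on $K_T$, and $\{\chi>0\}\subset K_{T'}$. We work on $\{\chi>0\}$, with $L=\Delta_{\omega_j}-\partial_{b_j}$. By \eqref{eq:diff} and \eqref{eq:lower}, both $L\chi$ and $|\nabla\chi|^2=D^2\vphi_j(b,b)$ are bounded there.

Let $e=\tr_{\omega_j}\omega_0$, and let $\kappa\ge 0$ bound the bisectional curvature of $\omega_0$ on $K_{T'}$ from above. The Chern--Lu inequality gives
$$
\Delta\log e\ge e^{-1}\ip{\Ric(\omega_j)}{\omega_0}_{\omega_j}-\kappa e.
$$
The Lie derivative of $\omega_j$ along $\partial_{b_j}$ is $\ddb f_j$, and that of $\omega_0$ is at most $C\omega_0$. Therefore
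$$
\partial_{b_j}\log e\le-e^{-1}\ip{\ddb f_j}{\omega_0}_{\omega_j}+C.
$$
Subtracting and using \eqref{eq:soliton}, we get $L\log e\ge-\kappa e-C$.

The function $h=\vphi_j-\vphi_0$ and its derivative $\partial_{b_j}h$ are bounded by Lemma \ref{lem:proper}. So $Lh=n-e-\partial_{b_j}h\le C-e$, and
$$
L\big(\log e-(\kappa+1)h+2\log\chi\big)\ge e-C\chi^{-2}.
$$
The function in parentheses attains its maximum over $\{\chi>0\}$, and at that point $\chi^2e\le C$. Since $h$ is bounded, $\chi^2e\le C$ everywhere. Thus $\omega_j\ge c\,\omega_0$ on $K_T$. The upper bound follows, because \eqref{eq:chartMA} and Lemma \ref{lem:proper} bound the determinant.
\end{proof}

\subsection{Finishing the proof}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
By Lemmas \ref{lem:proper} and \ref{lem:C2}, the functions $\psi^I_j$ and their complex Hessians are locally bounded. So they are locally bounded in $C^{1,\alpha}$, and the right-hand side of \eqref{eq:chartMA} is locally bounded in $C^\alpha$. The interior $C^{2,\alpha}$ estimate for the complex Monge--Amp\`ere equation with bounded Laplacian \cite{Wan}, followed by Schauder theory, gives local bounds on all derivatives.

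A subsequence of $\vphi_j$ therefore converges to a smooth convex solution $\vphi$ of \eqref{eq:MA} that is regular at every vertex of $P$. It defines a shrinker $\omega$ on $M$. By Lemma \ref{lem:growth}, we may also assume that $u_j$ converges locally uniformly on $P$. The limit is $u=\vphi^*$, and it is locally $C^{3/4}$ on $P$. For $y$ in the interior of $P$ the points $\nabla u_j(y)$ stay bounded, so $y$ is in the image of $\nabla\vphi$. Hence $\nabla\vphi$ is a diffeomorphism onto the interior of $P$, and \eqref{eq:MA} says that the moment measure of $\vphi$ is $\mu_P$.

Lemma \ref{lem:hessian} passes to the limit and gives
\begin{equation}\label{eq:limit}
\tau(\nu_i,\nu_i)\le\ell_i,\qquad D^2u\succeq\frac1NB,\qquad\Scal=n+f-|\nabla f|^2\ge0.
\end{equation}
By Lemma \ref{lem:proper}, the sublevel sets of $f$ are compact. So the moment map is proper, and its image is $P$. By \eqref{eq:limit}, the proper function $\sqrt{f+n+1}$ has bounded gradient, which shows that $\omega$ is complete.
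\end{proof}

\section{Analyzing the curvature}

The main input to Theorem \ref{thm:curv} is a converse to the second inequality in \eqref{eq:limit}. We need it only on $\frac12P=\{y:\ell_i(y)\ge\frac12\text{ for all }i\}$. Its proof uses the local estimates below, and is given in Section \ref{sec:twosided}.

\begin{prop}\label{prop:twosided}
There is a constant $A$ such that $D^2u\preceq A\,B$ on $\frac12P$.
\end{prop}

We work with the self-similar flow, parametrized by the backward time $\sigma=-t>0$. For $y\in\sigma P$, put
$$
u_\sigma(y)=\sigma u(y/\sigma)+\ip by\log\sigma+n\sigma(\log\sigma-1),\qquad\ell_i^\sigma(y)=\sigma+\ip{\nu_i}y,\qquad B_\sigma=\sum_i\frac{\nu_i\otimes\nu_i}{\ell^\sigma_i}.
$$
The Legendre transform of $u_\sigma$ is $\vphi_\sigma(x)=\sigma\vphi(x-b\log\sigma)-n\sigma(\log\sigma-1)$. Equation \eqref{eq:MA} gives
\begin{equation}\label{eq:flow}
-\partial_\sigma u_\sigma=\log\det D^2u_\sigma,\qquad-\partial_\sigma\vphi_\sigma=\log\det D^2\vphi_\sigma .
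\end{equation}
So $\ddb\vphi_\sigma$ is a K\"ahler--Ricci flow on $M$, with a proper moment map $y=\nabla\vphi_\sigma$ onto $\sigma P$. We keep the notation $\omega$ and $\tau$ for the evolving metric. Differentiating \eqref{eq:flow} gives $\Box y=0$ and $\partial_\sigma^2\vphi_\sigma=-\Scal$. In particular, by \eqref{eq:limit},
\begin{equation}\label{eq:concave}
\sigma\mapsto\vphi_\sigma(x)\ \text{ is concave.}
\end{equation}
We will also use the scaling relations $\lambda D^2u_{\lambda\sigma}(\lambda y)=D^2u_\sigma(y)$ and $\lambda B_{\lambda\sigma}(\lambda y)=B_\sigma(y)$.

Fix $y^*\in\frac34P$. Write $|v|_*^2=B(y^*)(v,v)$, and let $\det_*$ denote the determinant relative to $B(y^*)$. Since $\ell_i(y^*)\ge\frac14$,
\begin{equation}\label{eq:norm}
|\ip{\nu_i}v|\le\sqrt{\ell_i(y^*)}\,|v|_*\le2\ell_i(y^*)|v|_*.
\end{equation}
If $|y-y^*|_*\le\frac14$ and $\sigma\le2$, then $\ell_i^\sigma(y)\le6\ell_i(y^*)$. So \eqref{eq:limit} gives
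\begin{equation}\label{eq:unif}
D^2u_\sigma(y)\succeq\frac1{6N}B(y^*)
\end{equation}
whenever $y$ is interior to $\sigma P$. For a function $\chi(y)$ of the moment map we have $|\nabla\chi|^2=\tau(D_y\chi,D_y\chi)$ and $\Box\chi=-\tr(\tau D_y^2\chi)$. Hence, for $s\le\frac14$ and $\sigma\le 2$, the function
\begin{equation}\label{eq:chi}
\chi_s=s^2-|y-y^*|_*^2\qquad\text{satisfies}\qquad|\nabla\chi_s|+|\Box\chi_s|\le C\ \text{ on }\{\chi_s\ge0\}.
\end{equation}
The constant does not depend on $y^*$, and neither will any constant below.

\begin{lem}\label{lem:calabi}
The norm of $D^3u$ with respect to $D^2u$ is bounded on $\frac34P$. Consequently, there is $r_0\in(0,\frac14]$ such that for every $y^*\in\frac12P$ the ellipsoid
$$
E(y^*)=\{y:D^2u(y^*)(y-y^*,y-y^*)\le r_0^2\}
$$
lies in $\frac34P$, and $\frac12D^2u(y^*)\preceq D^2u\preceq2D^2u(y^*)$ on it.
\end{lem}
\begin{proof}
Apply \eqref{eq:PSS} on the open orbit, with the flat metric of the logarithmic coordinates. Then $\Gamma^k_{ij}=\vphi^{kl}\vphi_{ijl}$, where we omit the index $\sigma$, and $S=|\Gamma|^2$ is the square of the norm in question. At a point where $\tau=\mathrm I_n$,
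$$
\nabla_p\Gamma^k_{ij}-\nabla_{\bar p}\Gamma^k_{ij}=\sum_a(\vphi_{kpa}\vphi_{aij}-\vphi_{pia}\vphi_{ajk}-\vphi_{pja}\vphi_{aik}).
$$
Let $S'=\sum_a(\sum_i\vphi_{aii})^2$. Contracting with $p=k$, $i=j$ gives $S'-2S$. Contracting with $p=i$, $j=k$ gives $-S'$. So this tensor has norm at least $S/n$, and $\Box S\le-S^2/(2n^2)$.

Let $y^*\in\frac34P$. By \eqref{eq:norm}, the set $\{\chi_{1/4}\ge0\}$ lies in the interior of $\sigma P$ for $1\le\sigma\le2$. Lemma \ref{lem:cutoff} with $\chi=(2-\sigma)\chi_{1/4}$ then bounds $S$ at $y^*$ at time $\sigma=1$.

If $y^*\in\frac12P$, then \eqref{eq:limit} gives $|\ell_i-\ell_i(y^*)|\le r_0\sqrt{\ell_i(y^*)}\le\frac12\ell_i(y^*)$ on $E(y^*)$. So $E(y^*)\subset\frac34P$. For small $r_0$, the comparison of Hessians follows by integrating the bound on $D^3u$ along segments.
\end{proof}

In the next two lemmas we assume that, for some $A\ge1$,
\begin{equation}\label{eq:hyp}
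y^*\in\tfrac12P\qquad\text{and}\qquad D^2u(y^*)\preceq A\,B(y^*).
\end{equation}
We put $x^*=\nabla u(y^*)$ and
$$
\tilde u_\sigma(y)=u_\sigma(y)-u_1(y^*)-\ip{x^*}{y-y^*}-(1-\sigma)\log\det B(y^*).
$$
Then $-\partial_\sigma\tilde u_\sigma=\log\det_*D^2\tilde u_\sigma$. The first lemma shows that $\tilde u_\sigma$ stays bounded near $y^*$, even after the facets of $\sigma P$ arrive there.

\begin{lem}\label{lem:C0}
Assume \eqref{eq:hyp} and let $r=r_0/(2\sqrt A)$. Then $|\tilde u_\sigma(y)|\le C$ whenever $0<\sigma\le1$, $y\in\sigma P$ and $|y-y^*|_*\le r$.
\end{lem}
\begin{proof}
By Lemma \ref{lem:calabi}, we have $0\le\tilde u_1\le C$ on the ball $|y-y^*|_*\le2r$. The lower bound follows by integrating in $\sigma$ and using \eqref{eq:unif}.

For the upper bound, let $J_0=\{i:\ell_i(y^*)\le4\}$. By \eqref{eq:norm}, the other functions $\ell_i^\sigma$ are positive on this ball. With $\Theta=1/\chi_{2r}$, define the barrier
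$$
\bar u_\sigma=(2-\sigma)(\Theta+K)-\sum_{i\in J_0}\sqrt{\ell_i^\sigma}.
$$
We have $\Theta\ge1$, and \eqref{eq:norm} gives
$$
D^2\bar u_\sigma\preceq C\Big(\Theta^3+\sum_{i\in J_0}(\ell_i^\sigma)^{-3/2}\Big)B(y^*),\qquad-\partial_\sigma\bar u_\sigma=K+\Theta+\frac12\sum_{i\in J_0}(\ell^\sigma_i)^{-1/2}.
$$
So we can fix a large $K$ such that $\bar u_1\ge\tilde u_1$ and $-\partial_\sigma\bar u_\sigma>\log\det_*D^2\bar u_\sigma$.

Suppose that $\tilde u-\bar u$ is positive somewhere in
$$
\{\sigma_1\le\sigma\le1,\ y\in\sigma P,\ |y-y^*|_*<2r\},
$$
where $\sigma_1>0$. It tends to $-\infty$ as $|y-y^*|_*\to2r$, so it attains a positive maximum, at a time $\sigma<1$. The maximum is not on $\partial(\sigma P)$: moving inward by a small distance $s$ increases $-\bar u$ by at least a multiple of $\sqrt s$, and changes $\tilde u$ by $O(s^{3/4})$. At the maximum we therefore have
$$
-\partial_\sigma\bar u\le-\partial_\sigma\tilde u=\log{\det}_*D^2\tilde u\le\log{\det}_*D^2\bar u,
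$$
a contradiction. So $\tilde u\le\bar u$, and $\bar u\le C$ on the ball of radius $r$.
\end{proof}

For $m\in\RR^n$ let $h_m=e^{\ip m{x-x^*}}$. This is the squared modulus of a constant multiple $H_m$ of the monomial with exponent $m$. The function $H_m$ may be multi-valued, and
$$
|\partial H_m|^2=h_m\,D^2u_\sigma(m,m).
$$

\begin{lem}\label{lem:schwarz}
Assume \eqref{eq:hyp}. Let $\sigma_0\in(0,1]$ satisfy $y^*\in\sigma_0P$. Let $J$ be a set of indices such that $\ell_i^{\sigma_0}(y^*)\ge\eps>0$ for all $i\notin J$. Then there are $s,C>0$, depending only on $P$, $A$ and $\eps$, with the following property. If $|m|_*\le A$ and $\ip{\nu_i}m\in\{0,1\}$ for all $i\in J$, then
$$
h_m+|\partial H_m|^2\le C\qquad\text{on}\qquad\Omega_s=\{\sigma_0\le\sigma\le1,\ |y-y^*|_*\le s\}\subset M\times\RR.
$$
Moreover, $\ell^\sigma_i>0$ for $i\notin J$, and $\tilde u$ is bounded, in the range $\sigma_0\le\sigma\le1$, $y\in\sigma P$, $|y-y^*|_*\le4s$. If $\ip{\nu_i}m=0$ for all $i\in J$, then also $h_m\ge c$ and $D^2u_\sigma(m,m)\le C$ on $\Omega_s$.
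\end{lem}
\begin{proof}
For $i\notin J$ we have $\ell_i(y^*)\le(1+1/\eps)\ell_i^{\sigma_0}(y^*)$. So by \eqref{eq:norm} we can choose $s\le r/4$ such that these functions $\ell_i^\sigma$ are positive on the whole ball $|y-y^*|_*\le4s$ for $\sigma\ge\sigma_0$. Lemma \ref{lem:C0} bounds $\tilde u$ there.

Let $\delta=2s/A$. At a point of $\Omega_{2s}$ we have $y+\delta m\in\sigma P$, so by convexity
$$
\log h_m=\ip m{\nabla\tilde u_\sigma(y)}\le\frac{\tilde u_\sigma(y+\delta m)-\tilde u_\sigma(y)}\delta\le C.
$$
The set $\Omega_{2s}$ is compact and meets only the divisors indexed by $J$. Along these, the exponent of $H_m$ is $0$ or $1$. So $H_m$ has a holomorphic branch near each point of $\Omega_{2s}$.

Put $F=|\partial H_m|^2$. By \eqref{eq:schwarz} and \eqref{eq:chi},
$$
\Box(\log F+h_m+2\log\chi_{2s})\le-F+C\chi_{2s}^{-2}.
$$
At time $\sigma=1$ we have $F\le C$, by \eqref{eq:hyp} and Lemma \ref{lem:calabi}. The maximum principle gives $\chi_{2s}^2F\le C$ on $\Omega_{2s}$, and so $F\le C$ on $\Omega_s$. The last assertion follows by applying these bounds to both $m$ and $-m$.
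\end{proof}

We can now bound the curvature.

\begin{proof}[Proof of Theorem \ref{thm:curv}]
If $J$ is not contained in a vertex, then $\sum_{i\in J}\ell_i$ has no zero on $P$. It attains its infimum, so it is bounded below by a positive constant. Hence there is $\eps_0\in(0,1)$ such that each set $\{i:\ell_i(y)<\eps_0\}$ is contained in a vertex. In other words, $\rho\ge\eps_0$.

Fix $y^0\in P$ and a vertex $I$ that attains the maximum in $\rho(y^0)$. Set
$$
\lambda=\max(2,\rho(y^0)),\qquad y^*=y^0/\lambda,\qquad\sigma_0=1/\lambda,\qquad J=\{i\in I:\ell_i(y^*)\le2\}.
$$
By scaling, it suffices to prove that $|\Rm|\le C$ over $y^*$ at time $\sigma_0$. Proposition \ref{prop:twosided} gives \eqref{eq:hyp}. For $i\notin I$ we have $\ell_i^{\sigma_0}(y^*)=\ell_i(y^0)/\lambda\ge\eps_0/2$, and for $i\in I\setminus J$ we have $\ell_i^{\sigma_0}(y^*)\ge1$. So Lemma \ref{lem:schwarz} applies with $\eps=\eps_0/2$.

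\paragraph{A flat reference metric:}
We choose a basis $(m_k)_{k\in I}$ of $\RR^n$. For $k\in J$, let $m_k$ be the corresponding vector of the basis dual to $(\nu_i)_{i\in I}$. It satisfies $|m_k|_*\le C$, because $y^*\in\frac12P$. For the remaining vectors, take a $|\cdot|_*$-orthonormal basis of $\{m:\ip{\nu_i}m=0\text{ for }i\in J\}$. For $k\in J$, the $k$-th coefficient of a vector $v$ in this basis is $\ip{\nu_k}v$, whose absolute value is at most $\sqrt2|v|_*$. So the Gram matrix of $(m_k)$ with respect to $B(y^*)$ is bounded above and below.

The functions $H_{m_k}$ are holomorphic coordinates near each point of $\Omega_s$, and
$$
\hat\omega=\sum_k\sqrt{-1}\,dH_{m_k}\wedge d\overline{H_{m_k}}
$$
is a well-defined flat metric there. After enlarging $A$, Lemma \ref{lem:schwarz} gives $\tr_\omega\hat\omega\le C$ on $\Omega_s$.

\paragraph{The volume form:}
We next bound $\omega^n/\hat\omega^n$ from above, and by continuity we may work on the open orbit. Let $\bar m=\sum_{k\in J}m_k$, let $\tilde x=x-x^*$, and define
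$$
\psi_\sigma(\tilde x)=(\tilde u_\sigma)^*(\tilde x)+\sigma\ip{\bar m}{\tilde x}.
$$
Since $c\le h_{m_k}\le C$ for $k\notin J$, on $\Omega_s$ we have
$$
\log\frac{\omega^n}{\hat\omega^n}=-\log{\det}_*D^2u_\sigma-\sum_{k\in I}\log h_{m_k}+O(1)=-\partial_\sigma\psi_\sigma+O(1).
$$
Consider a point of $\Omega_s$ with $\sigma\le\frac34$ and moment image $y$. For $i\in J$ we have $\ell_i^{\sigma+\delta}(y-\delta\bar m)=\ell_i^\sigma(y)$. So for a small fixed $\delta\le\frac14$, the point $y-\delta\bar m$ lies in $(\sigma+\delta)P$ and within distance $4s$ of $y^*$. We use it as a competitor in the Legendre transform at time $\sigma+\delta$. Together with \eqref{eq:concave}, this gives
$$
-\partial_\sigma\psi_\sigma\le\frac{\psi_\sigma-\psi_{\sigma+\delta}}\delta\le\frac{\tilde u_{\sigma+\delta}(y-\delta\bar m)-\tilde u_\sigma(y)}\delta\le C.
$$
Combined with the bound on the trace, this shows that $C^{-1}\hat\omega\le\omega\le C\hat\omega$ on $\Omega_s\cap\{\sigma\le\frac34\}$.

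\paragraph{Higher derivatives:}
Let $\Gamma$ be taken with respect to $\hat\omega$, and let $e=\tr_\omega\hat\omega$. By \eqref{eq:schwarz} and the equivalence of the two metrics,
$$
\Box e=-\sum_k|\nabla\partial H_{m_k}|^2\le-c\big(|\Gamma|^2+|\nabla e|^2\big).
$$
We apply the second part of Lemma \ref{lem:cutoff} twice. First take $F_0=e$, $F_1=|\Gamma|^2$, $F_2=|\nabla\Gamma|^2+|\bar\nabla\Gamma|^2$ and $\chi=(\frac34-\sigma)\chi_s$. This bounds $|\Gamma|$ on $\Omega_{s/2}\cap\{\sigma\le\frac58\}$. On that set, \eqref{eq:PSS} gives
$$
\Box|\Gamma|^2\le-c\big(|\Rm|^2+\big|\nabla|\Gamma|^2\big|^2\big).
$$
Now take $F_0=|\Gamma|^2$, $F_1=|\Rm|^2$, $F_2=c|\nabla\Rm|^2$ and $\chi=(\frac58-\sigma)\chi_{s/2}$. Since $\sigma_0\le\frac12$, we obtain $|\Rm|\le C$ over $y^*$ at time $\sigma_0$. This proves $|\Rm|\le C/\rho\le C/\eps_0$.

\paragraph{Quadratic decay:}
Suppose that $\pi$ is an isomorphism over the complement of the apex. Then every proper face of the cone generated by $\nu_1,\dots,\nu_N$ belongs to the fan of $M$. So for each non-zero $m\in\cC$, the set $\{i:\ip{\nu_i}m=0\}$ is contained in a vertex. By compactness and homogeneity,
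$$
\max_I\min_{i\notin I}\ip{\nu_i}m\ge c|m|\qquad\text{for }m\in\cC.
$$
Since $P$ is the sum of $\cC$ and a compact set, and $\rho\ge\eps_0$, we get $\rho(y)\ge c(1+|y|)$. Finally, on a complete shrinker $f\ge cd^2-C$ \cite{CZ}, and here $f\le C|y|$. So $\rho\ge c(1+d)^2$.
\end{proof}

\subsection{Establishing the two-sided Hessian bound}\label{sec:twosided}

\begin{proof}[Proof of Proposition \ref{prop:twosided}]
For a quadratic form $\tau$ and a subspace $V$, we write $\det(\tau|_V)$ for the determinant in a Euclidean orthonormal basis of $V$. We will use Jacobi's identity for positive definite forms,
\begin{equation}\label{eq:jacobi}
\det(\tau^{-1})=\frac{\det(\tau^{-1}|_{V^\perp})}{\det(\tau|_V)}.
\end{equation}

\paragraph{Non-collapsing:}
We claim that if $V$ is spanned by some of the $\nu_i$ and $y^*\in\frac12P$, then at time $\sigma=1$ the form $\tau_*=\tau(y^*)$ satisfies
\begin{equation}\label{eq:noncollapse}
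\det(\tau_*|_V)\ge c.
\end{equation}
By Theorem \ref{thm:exist}, $(M,g,e^{-f}d\Vol)$ is a complete $\mathrm{CD}(\frac12,\infty)$ manifold of finite mass. Let $\zeta$ be Lipschitz and compactly supported, with $\int\zeta^2d\Vol=1$. Apply the logarithmic Sobolev inequality of Bakry and \'Emery \cite{BE} to $\zeta e^{f/2}$, integrate by parts, and use $\Delta f=|\nabla f|^2-f=n-\Scal$. As in \cite{CN}, the result is
$$
-\log\Vol(\operatorname{supp}\zeta)\le\int\zeta^2\log\zeta^2\,d\Vol\le\int\big(4|\nabla\zeta|^2+\Scal\,\zeta^2\big)\,d\Vol+C,
$$
where the first inequality is Jensen's.

The subspace $V$ is rational, so it defines a subtorus $T_V\subset T^n$. Take $\zeta$ proportional to
$$
\big(r_0^2-\tau_*^{-1}(y-y^*,y-y^*)\big)_+\cdot\big(1-\operatorname{dist}_{\tau_*}(\theta,T_V)\big)_+.
$$
By Lemma \ref{lem:calabi}, on $E(y^*)\times T^n$ the metric $g$ is within a factor $2$ of the constant metric determined by $\tau_*$. Balls in the flat torus $T^n/T_V$ satisfy volume doubling with constant $2^n$. Hence $\int|\nabla\zeta|^2d\Vol\le C$. Lemma \ref{lem:calabi} also bounds $|\nabla\log\det\tau|$ on the support of $\zeta$. Since $\Scal=-\Delta\log\det\tau$, an integration by parts gives $\int\Scal\,\zeta^2d\Vol\le C$. We conclude that $\Vol(\operatorname{supp}\zeta)\ge c$.

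On the other hand, $E(y^*)$ has Lebesgue measure $C\sqrt{\det\tau_*}$. The angular part of the support has measure at most $C\sqrt{\det(\tau_*^{-1}|_{V^\perp})}$, with a constant that is uniform because there are finitely many choices of $V$. By \eqref{eq:jacobi}, $\Vol(\operatorname{supp}\zeta)\le C\sqrt{\det(\tau_*|_V)}$, and \eqref{eq:noncollapse} follows.

\paragraph{The largest scale:}
Fix $y^0\in P$. For $\sigma\ge2$, let $A(\sigma)$ be the least constant such that
$$
D^2u_\sigma(y^0)\preceq A(\sigma)B_\sigma(y^0).
$$
By scaling, it suffices to bound $A(2)$ independently of $y^0$. Put $a_i=\max(2,\ip{\nu_i}{y^0})$, and let $\lambda_1>\dots>\lambda_p=2$ be the distinct numbers among $a_1,\dots,a_N$ and $2$. Note that $p\le N+1$. The point $y^0/\lambda_1$ lies in
$$
\{y:-\tfrac12\le\ip{\nu_i}y\le1\text{ for all }i\},
$$
which is a fixed compact subset of the interior of $P$. So $A(\lambda_1)\le C$.

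\paragraph{Passing to the next scale:}
Suppose that $A(\lambda_k)\le A_k$, where $k<p$ and $A_k\ge1$. Write $\lambda=\lambda_k$ and $\sigma=\lambda_{k+1}$, and let
$$
J=\{i:a_i\le\sigma\},\qquad V=\operatorname{span}\{\nu_i:i\in J\}.
$$
For $i\notin J$ we have $\ip{\nu_i}{y^0}\ge\lambda$. So Lemma \ref{lem:schwarz} applies with $y^*=y^0/\lambda$, $\sigma_0=\sigma/\lambda$ and $\eps=1$. After scaling back, it gives
$$
D^2u_\sigma(y^0)(m,m)\le C(A_k)\,B_\lambda(y^0)(m,m)\le C(A_k)\,B_\sigma(y^0)(m,m)\qquad\text{for }m\in V^\perp.
$$
It remains to control the directions in $V$. Since $y^0/\sigma\in\frac12P$, inequality \eqref{eq:noncollapse} gives, at the point $y^0$,
$$
\det\big((D^2u_\sigma)^{-1}|_V\big)\ge c\,\sigma^{\dim V}.
$$
For $i\in J$ we have $B_\sigma^{-1}(\nu_i,\nu_i)\le\ell^\sigma_i(y^0)\le2\sigma$, and therefore $\det(B_\sigma^{-1}|_V)\le C\sigma^{\dim V}$. Applying \eqref{eq:jacobi} to both forms, we obtain
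$$
\det D^2u_\sigma(y^0)\le C(A_k)\det B_\sigma(y^0).
$$
By \eqref{eq:limit}, every eigenvalue of $D^2u_\sigma$ relative to $B_\sigma$ is at least $1/N$. So all of them are bounded above, and $A(\lambda_{k+1})\le A_{k+1}$ for a constant $A_{k+1}$ that depends only on $A_k$ and $P$. After at most $N$ steps we reach $\lambda_p=2$, which completes the proof.
\end{proof}

\begin{remark}
The curvature need not decay in general. On $\PP^1\times\CC$ the function $\rho$ is bounded, and the product shrinker has constant positive scalar curvature. When $\rho$ fails to grow linearly, Theorem \ref{thm:curv} bounds the curvature at infinity but does not identify the asymptotic geometry. Our arguments also rely on the full torus symmetry, so they leave the non-toric existence and curvature problems open.
\end{remark}

\end{document}
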